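\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\s}{\mathbf{s}}
\newcommand{\bv}{\mathbf{b}}
\newcommand{\ev}{\mathbf{e}}
\newcommand{\yv}{\mathbf{y}}
\newcommand{\Zv}{\mathbf{Z}}
\newcommand{\Yv}{\mathbf{Y}}
\newcommand{\Uv}{\mathbf{U}}
\newcommand{\thv}{\boldsymbol{\theta}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\gen}{\mathcal{L}}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}
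\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}

\begin{document}
\title[The KPZ equation on a ring with several slopes]
{The KPZ equation on a ring with several slopes:\\ exact joint cumulants and the winding number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $k$ solutions of the KPZ equation on a ring which have different
slopes and are driven by one noise. We show that the growth rate of their joint
moments of arbitrary real orders is real-analytic, and express it through a
function of one variable which solves a closed integral equation. This equation
yields all large-time joint cumulants by an explicit recursion.

In particular, we evaluate in closed form the covariance of two heights and the
diffusivity of the winding number of the continuum directed polymer on a
cylinder. We also find the joint fluctuations of all quenched cumulants of the
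winding number. The proof combines random cumulative operators which integrate
from the left and from the right.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Definition of the process}

Fix $L>0$. Let $\xi$ be a space-time white noise on
$\R_{\ge0}\times(\R/L\Z)$, viewed as an $L$-periodic noise on the line. For
$\theta\in\R$, let $Z_\theta$ be the It\^o solution of
\begin{equation}\label{SHE}
 \partial_tZ_\theta=\tfrac12\partial_x^2Z_\theta+Z_\theta\,\xi,
 \qquad Z_\theta(0,x)=e^{\theta x}.
\end{equation}
Then $h_\theta:=\log Z_\theta$ solves the KPZ equation on the ring with
\emph{slope} $\theta$, that is, $h_\theta(t,x+L)=h_\theta(t,x)+\theta L$.

All slopes share the same noise. A single slope can be removed by a Galilean
shear, but several slopes cannot be removed at once. Our aim is to compute
\begin{equation}\label{Lambda}
 \Lambda(\s;\thv):=\lim_{t\to\infty}\frac1t\log
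 \E\prod_{i=1}^kZ_{\theta_i}(t,0)^{s_i},\qquad \s,\thv\in\R^k .
\end{equation}
As is customary, we call the $\s$-derivatives of $\Lambda$ at $\s=0$ the
\emph{large-time joint cumulants} of the heights.

\subsection{Polymer model}

Let $\ZZ_{t',t}(x,y)$ be the Green function of \eqref{SHE} on the line, from
$(t',y)$ to $(t,x)$. The displacement $X_t$ of the continuum directed polymer
has random density proportional to $\ZZ_{0,t}(0,\cdot)$. Up to rounding and sign,
$X_t/L$ is the number of times the polymer winds around the cylinder. Writing
$\mathbf E^\xi$ for the expectation with the noise frozen, we have
\begin{equation}\label{quenched}
 \mathbf E^\xi e^{\theta X_t}=Z_\theta(t,0)/Z_0(t,0).
\end{equation}
Thus the winding number is governed by the joint law of several slopes. Its
\emph{quenched cumulants} are
$\mathsf c_n(t):=\partial_\theta^n h_\theta(t,0)|_{\theta=0}$, $n\ge1$.

\subsection{Relation to earlier work}

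For one slope, Brunet and Derrida \cite{BD} predicted the cumulants by
continuing Bethe equations in the number of replicas. Brunet \cite{Br} extended
the calculation far enough to predict a closed formula for the variance of the
winding number. The method has since been applied on an interval \cite{BLD} and
to two non-crossing polymers \cite{DLD}. It is not rigorous; see the discussion
in \cite{BLD}. The analogue of the winding number for the totally asymmetric
exclusion process was treated in \cite{DE}.

The rigorous results concern Gaussian fluctuations. Gu and Komorowski proved
central limit theorems for the height \cite{GK1} and for the winding number
\cite{GK2}. The variances have been represented as expectations of functionals
of Brownian bridges; see \cite{DGK} and the survey \cite{GK3}. The work closest
to ours is that of Corwin, Gu and Sorensen \cite{CGS}. They constructed the
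jointly invariant measures for several slopes and proved that the heights have
a Gaussian limit jointly in $\theta$. They also made a conjecture about the
fluctuations of the quenched cumulants.

We know of no proof of a closed formula for the winding diffusivity. For
$k\ge2$, which is the subject of this paper, we know of no description of the
whole function \eqref{Lambda}, even a conjectural one.

\subsection{Joint moments}

\begin{theorem}\label{thm:growth}
The limit \eqref{Lambda} exists and is real-analytic in $(\s,\thv)\in\R^{2k}$.
The vector $t^{-1}(h_{\theta_i}(t,0))_{i=1}^k$ satisfies a large deviation
principle with speed $t$, whose rate function is the Legendre transform of
$\Lambda(\,\cdot\,;\thv)$. After centering and scaling by $\sqrt t$, the heights
converge, with all moments, to a Gaussian vector whose covariance is the Hessian
of $\Lambda$ at $\s=0$.
\end{theorem}

The Gaussian limit itself is known \cite{CGS}. To describe $\Lambda$, we use
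throughout the notation
\[
 a_i:=L\theta_i,\qquad \sh y:=2\sinh(y/2).
\]
Assume that $\theta_1<\dots<\theta_k$. For $x\in\R$ and $\tau\in(0,\infty)^k$,
the equation
\begin{equation}\label{roots}
 \sh(b-x)=\sum_{i=1}^k\frac{\tau_i}{\sh(b-a_i)}
\end{equation}
has $k+1$ real roots $b_j=b_j(x,\tau)$, and they interlace with the $a_i$:
\begin{equation}\label{interlace}
 b_0<a_1<b_1<\dots<a_k<b_k .
\end{equation}
At $\tau=0$ they become $x,a_1,\dots,a_k$, in some order. For a smooth function
$F$ on $[0,\infty)^k$ which decays rapidly with all its derivatives, put
\[
 I^\s F:=\int_{(0,\infty)^k}F(\tau)\prod_{i=1}^k
 \frac{\tau_i^{-s_i-1}\,d\tau_i}{\Gamma(-s_i)},\qquad s_1,\dots,s_k<0 .
\]
Integration by parts extends $I^\s F$ to an entire function of $\s$, and
$I^0F=F(0)$.

\begin{theorem}\label{thm:main}
Let $\theta_1<\dots<\theta_k$. There is a positive function $r(b)=r(b;\s)$,
real-analytic in $(b,\s)\in\R^{k+1}$ and equal to $1$ at $\s=0$, such that
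$\rho(b):=e^{-b^2/2L}r(b)$ has the following properties.
\begin{enumerate}[\rm(i)]
\item For every $\s\in\R^k$ there is a constant $C(\s)$ such that
\begin{equation}\label{main_eq}
 I^\s\Big[\prod_{j=0}^k\rho\big(b_j(x,\cdot)\big)\Big]=C(\s)\,e^{-x^2/2L}
 \qquad\text{for all }x\in\R .
\end{equation}
\item With $g_l(b):=\log\rho(b)-\sum_{i\ne l}s_i\log|\sh(b-a_i)|$, we have
\begin{equation}\label{main_Lambda}
 \Lambda(\s;\thv)=\sum_{l=1}^k\frac{s_l}{2}
 \Big[g_l'(a_l)^2+(1-s_l)\,g_l''(a_l)-\frac{1-s_l^2}{12}\Big]
 -\sum_{i<l}\frac{s_is_l}{\sh^2(a_l-a_i)} .
\end{equation}
\item Equation \eqref{main_eq} determines the Taylor coefficients of $\log r$
at $\s=0$ recursively, up to additive constants which do not enter
\eqref{main_Lambda}. Hence every large-time joint cumulant is given by finitely
many explicit iterated integrals.
\end{enumerate}
\end{theorem}

\begin{remark}
Uniqueness for \eqref{main_eq} is asserted only in the sense of (iii). By
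analyticity, this determines $\Lambda$ for all real $\s$, and also at
coinciding slopes. For $k=1$, \eqref{main_eq} is a quadratic relation of the
kind found in \cite{BD}. For general $k$ it has degree $k+1$, and it still
involves only one unknown function.
\end{remark}

\subsection{Covariance and winding number}

The first step of the recursion gives the following.

\begin{corollary}\label{cor:cov}
We have $t^{-1}\mathrm{Cov}\big(h_\theta(t,0),h_{\theta'}(t,0)\big)\to
R(\theta-\theta')$, where $R$ is real-analytic and, with $y=L|\theta|$,
\begin{equation}\label{R}
 R(\theta)=\frac1{2L^2}\int_0^\infty p(p+y)
 \Big(\coth\frac p2+\coth\frac{p+y}2\Big)e^{-p(p+y)/L}\,dp .
\end{equation}
\end{corollary}

\begin{theorem}\label{thm:winding}
As $t\to\infty$, the following hold.
\begin{enumerate}[\rm(i)]
\item The winding diffusivity is
\begin{equation}\label{Sigma}
 \Sigma^2:=\lim_{t\to\infty}\frac1t\,\E\,\mathbf E^\xi X_t^2
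 =\frac1L\int_0^\infty p^2\Big(2-\frac{p^2}L\Big)\coth\frac p2\;e^{-p^2/L}\,dp .
\end{equation}
\item The variables $t^{-1/2}(\mathsf c_n(t)-t\mathbf 1_{n=2})$, $n\ge1$,
converge jointly to a centered Gaussian family with covariances
$(-1)^{n}R^{(n+n')}(0)$. Their covariances converge as well.
\item Under the annealed law $\E\,\mathbf E^\xi$, the velocity $X_t/t$ satisfies
a large deviation principle with speed $t$. Its rate function is the Legendre
transform of $\theta\mapsto\Lambda(1,-1;\theta,0)$.
\end{enumerate}
\end{theorem}

Formula \eqref{Sigma} gives $\Sigma^2\sim\sqrt{\pi L}/8$ as $L\to\infty$, and
$\Sigma^2=1+L^2/360+O(L^3)$ as $L\to0$. It evaluates the quantity computed by
replicas in \cite{Br}; we do not translate it into the units used there.

\subsection{Cumulative operators in two directions}

Our method resembles an idea from the work of Corwin and Petrov on the
$q$-PushASEP \cite{CP}. There the difference operator $\nabla$, which governs
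the right jumps, is paired with its inverse, a cumulative sum, which governs the
left jumps. Both respect the same many-body structure, so the two directions of
motion can be used together.

We work with inverses of random first order operators. Such an inverse
depends on a parameter $b$. On functions of slope $\theta_i$ it integrates from
the left if $b<a_i$, and from the right if $b>a_i$. The averaged operators
commute, and $r(b)$ is their common Perron eigenvalue. The generator of
\eqref{SHE} appears as $b\to-\infty$. The closed equation \eqref{main_eq} comes
from composing $k+1$ of these operators with parameters as in
\eqref{interlace}, so that every slope is integrated from both sides. No
continuation from integer moments is needed.

In the language of integrable systems, our operators are Baxter operators, in
the spirit of \cite{PG,KSS}. Equation \eqref{main_eq} plays the role of the
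quantum Wronskian of a nested Bethe ansatz, cf.\ \cite{KLWZ}. The commutation
relation is a form of the Burke property of the periodic Pitman transform
\cite{CGS}, or of the geometric $R$-matrix \cite{LP}, and we include a short
proof of it. The main new ingredient is Proposition \ref{prop:indep}.

\subsection{Outline}

In \S\ref{sec:cum} we prove two identities for cumulative operators. In
\S\ref{sec:eig} we construct their common eigenfunction and prove Theorem
\ref{thm:growth}. Theorem \ref{thm:main} and Corollary \ref{cor:cov} are proved
in \S\ref{sec:solve}, and Theorem \ref{thm:winding} in \S\ref{sec:wind}.
Constants $c,C>0$ may change from line to line.

\section{Cumulative operators}\label{sec:cum}

\subsection{Definition and two identities}

Let $\CC_a$ be the set of positive continuous functions on $\R$ with
$Z(x+L)=e^aZ(x)$. For $\phi\in\CC_b$ and $Z\in\CC_a$, define
$G_\phi Z\in\CC_a$ by
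\begin{equation}\label{G}
 G_\phi Z(x):=e^{(a-b)/2}\int_{x-L}^x\frac{\phi(x)}{\phi(y)}Z(y)\,dy .
\end{equation}
By summing a geometric series, $G_\phi Z/|\sh(a-b)|$ is the integral of
$\phi(x)Z(y)/\phi(y)$ over $y<x$ if $b<a$, and over $y>x$ if $b>a$. If $b=a$,
then $G_\phi Z=\phi\int_0^LZ/\phi$, so $G_\phi$ has rank one.

Let $B$ be a standard Brownian bridge on $[0,L]$, extended periodically. We call
$\phi(x)=e^{B(x)+bx/L}$ a \emph{random weight with parameter $b$}. For
$\Zv=(Z_1,\dots,Z_k)\in\prod_i\CC_{a_i}$, put
$G_\phi\Zv:=(G_\phi Z_1,\dots,G_\phi Z_k)$ and
\[
 \A_bF(\Zv):=\E F(G_\phi\Zv).
\]

\begin{proposition}\label{prop:commute}
If $\phi,\phi'$ are independent random weights with parameters $b,b'$, then
$G_\phi G_{\phi'}\Zv$ and $G_{\phi'}G_\phi\Zv$ have the same law. Thus
$\A_b\A_{b'}=\A_{b'}\A_b$.
\end{proposition}

For $a_1<\dots<a_k$, define
\[
 \Omega(\bv):=\frac{\prod_{j<j'}\sh(b_{j'}-b_j)}{\prod_{i,j}|\sh(b_j-a_i)|}
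\]
when \eqref{interlace} holds, and $\Omega(\bv):=0$ otherwise. Let
$S(\bv):=\sum_jb_j-\sum_ia_i$.

\begin{proposition}\label{prop:indep}
Let $\log\phi_0,\dots,\log\phi_k$ be independent Brownian motions on $[0,L]$.
Put $b_j=\log\phi_j(L)$, and extend $\phi_j$ to an element of $\CC_{b_j}$. Fix
$\Zv$, and put
\[
 Y_i:=\frac{G_{\phi_k}\cdots G_{\phi_0}Z_i}{\prod_j|\sh(a_i-b_j)|},
 \qquad i=1,\dots,k.
\]
Then, for all measurable $F,g\ge0$,
\begin{equation}\label{indep}
 \E\big[\Omega(\bv)F(\Yv)\,g(S(\bv))\big]
 =\E\big[\Omega(\bv)F(\Yv)\big]\cdot\E g(b_0).
\end{equation}
\end{proposition}

Informally, the $k+1$ random inputs produce $k$ outputs, and what is left over
is a free Brownian motion. We prove both propositions on a lattice, where they
amount to changes of variables, and then pass to the limit.

\subsection{Lattice operators}

Fix $n\ge2$. Let $T$ be the shift, $Ty(x)=y(x+1)$, acting on functions on $\Z$.
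For $\alpha>0$, let $E_\alpha$ be the space of functions with
$y(x+n)=\alpha y(x)$, with coordinates $y(1),\dots,y(n)$. For a positive
$n$-periodic sequence $w$, put $D_w:=T-w$ and $\beta(w):=w_1\cdots w_n$. The
kernel of $D_w$ is spanned by a positive element of $E_{\beta(w)}$. On
$E_\alpha$ we have $\det D_w=\pm(\alpha-\beta(w))$ and
\begin{equation}\label{inverse}
 D_w^{-1}z(x)=\frac{\alpha}{\alpha-\beta(w)}\sum_{x'=x-n}^{x-1}
 w_{x'+1}\cdots w_{x-1}\,z(x').
\end{equation}
Given $\mathbf w=(w^0,\dots,w^k)$, write $\beta_j=\beta(w^j)$ and
\[
 \DD:=D_{w^0}\cdots D_{w^k}=T^{k+1}+d_1T^k+\dots+d_{k+1}.
\]
The coefficients are $n$-periodic, and
\begin{equation}\label{coeffs}
 -\sum_{x=1}^nd_1(x)=\sum_{j}\sum_{x=1}^nw^j_x,\qquad
 v_x:=(-1)^{k+1}d_{k+1}(x)=\prod_jw^j_x .
\end{equation}

\begin{lemma}\label{lem:jac}
The Jacobian of $\mathbf w\mapsto(d_1,\dots,d_{k+1})$ equals
$\pm\prod_{j<j'}(\beta_{j'}-\beta_j)$. The map is injective on each region where
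the $\beta_j$ are distinct and have a prescribed order.
\end{lemma}

\begin{proof}
Consider the map $(M,w)\mapsto MD_w$, where $M$ is monic of order $p$ with
periodic coefficients. Its differential is
$(\delta M,\delta w)\mapsto\delta M\,D_w-M\,\delta w$. Let $\phi$ span the kernel
of $D_w$. An operator $P$ of order at most $p$ is uniquely of the form
$QD_w+\phi^{-1}(P\phi)$, and the change of coordinates
$P\mapsto(Q,\phi^{-1}(P\phi))$ is unitriangular. In these coordinates the
differential is block triangular. Its diagonal blocks are the identity and
$\delta w\mapsto-\phi^{-1}M(\phi\,\delta w)$. So the Jacobian is
$\pm\det M|_{E_{\beta(w)}}$, and the formula follows by induction on the number
of factors.

The $\beta_j$ are the roots of $\alpha\mapsto\det\DD|_{E_\alpha}$. If they are
distinct, the kernel of $\DD$ in $E_{\beta_k}$ equals that of $D_{w^k}$. This
recovers $w^k$, and then the other factors one by one.
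\end{proof}

From now on the $w^j_x$ are independent Gamma variables with shape
$\lambda+\frac12$ and rate $\lambda:=n/L$. By \eqref{coeffs}, their joint density
depends only on $\DD$. It is proportional to
\begin{equation}\label{density}
 \prod_{x=1}^nv_x^{\lambda-1/2}e^{\lambda d_1(x)} .
\end{equation}

\begin{lemma}\label{lem:swap}
The triples $(\beta_0,\beta_1,D_{w^0}D_{w^1})$ and
$(\beta_1,\beta_0,D_{w^0}D_{w^1})$ have the same law.
\end{lemma}

\begin{proof}
Let $\beta_0\ne\beta_1$, and let $\phi>0$ span the kernel of $D_{w^0}$. By
\eqref{inverse}, $y:=D_{w^1}^{-1}\phi\in E_{\beta_0}$ has constant sign. Put
$\tilde w^1_x:=y(x+1)/y(x)$. Since $D_{w^0}D_{w^1}y=0$, we have
$D_{w^0}D_{w^1}=D_{\tilde w^0}D_{\tilde w^1}$ with
$\tilde w^0=w^0w^1/\tilde w^1>0$, and $\beta(\tilde w^1)=\beta_0$. Hence the
regions $\beta_0<\beta_1$ and $\beta_0>\beta_1$ have the same image. By Lemma
\ref{lem:jac} and \eqref{density}, they give it the same measure.
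\end{proof}

\subsection{The interlacing identity}

Let $a_1<\dots<a_k$, $\alpha_i=e^{a_i}$ and $b_j=\log\beta_j$. Fix positive
$z_i\in E_{\alpha_i}$, and put $y_i:=\DD^{-1}z_i\in E_{\alpha_i}$.

\begin{lemma}\label{lem:indep}
Identity \eqref{indep} holds on the lattice, with $\yv=(y_1,\dots,y_k)$ in place
of $\Yv$.
\end{lemma}

\begin{proof}
Let $W(x):=\det[y_i(x+l-1)]_{i,l=1}^k$. This is a rational function of
$\mathbf w$, and it is not identically zero. Indeed, take constant sequences
$w^j$ and let $\beta_i\downarrow\alpha_i$ for $i=1,\dots,k$. By \eqref{inverse},
a suitable multiple of $y_i$ tends to $x\mapsto\alpha_i^{x/n}$, and these limits
give a nonzero Vandermonde determinant. We may therefore restrict to the open
set $\mathcal R$ on which \eqref{interlace} holds and $W$ has no zeros.

\smallskip
\emph{Change of variables.} Consider the map $\Phi\colon\mathbf w\mapsto(\yv,v)$
on $\mathcal R$. Given $(\yv,v)$, the $k$ equations $\DD y_i(x)=z_i(x)$ form a
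linear system for $d_1(x),\dots,d_k(x)$ with determinant $\pm W(x+1)$. So $\DD$
is determined by $(\yv,v)$, and $\Phi$ is injective by Lemma \ref{lem:jac}.
Cramer's rule gives
\begin{equation}\label{cramer}
 -d_1(x)=\gamma_x(\yv)+v_x\,\frac{W(x)}{W(x+1)},
\end{equation}
where $\gamma_x$ does not depend on $v$.

At fixed $v$ we have $\DD\,\delta y_i=-\delta\DD\,y_i$. Therefore the Jacobian of
$(d_1,\dots,d_k)\mapsto\yv$ is
$\pm\prod_xW(x+1)\big/\prod_{i,j}(\alpha_i-\beta_j)$. Together with Lemma
\ref{lem:jac}, this shows that $\Phi$ is a diffeomorphism onto its image, and
that
\begin{equation}\label{change}
 \frac{\prod_{j<j'}(\beta_{j'}-\beta_j)}{\prod_{i,j}|\alpha_i-\beta_j|}\,d\mathbf w
 =\frac{d\yv\,dv}{\prod_{x=1}^n|W(x+1)|}.
\end{equation}
The fraction on the left is a constant multiple of $\Omega(\bv)$.

\smallskip
\emph{The image is a product.} Fix a $\yv$ which occurs in the image. The set
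$\mathcal S$ of $v\in(0,\infty)^n$ with $(\yv,v)\in\Phi(\mathcal R)$ is open and
nonempty. We claim that it is also closed in $(0,\infty)^n$.

Suppose that points of $\mathcal S$ converge to a positive $v$. By
\eqref{coeffs} and \eqref{cramer}, the corresponding $w^j_x$ are bounded above.
As their products over $j$ converge to $v_x>0$, they are also bounded away from
zero. Pass to a convergent subsequence. No $\beta_j$ can tend to an $\alpha_i$.
Indeed, the sums in \eqref{inverse} have positive coefficients, so this would
force $|y_i|\to\infty$, whereas $y_i$ is fixed. Hence the limit lies in
$\mathcal R$, and the claim follows.

Thus $\mathcal S=(0,\infty)^n$. Since $-\sum_xd_1(x)>0$ on $\mathcal S$,
\eqref{cramer} also shows that $W(x)/W(x+1)>0$ for all $x$.

\smallskip
\emph{Conclusion.} Put $\hat w_x:=v_xW(x)/W(x+1)$. By \eqref{density},
\eqref{cramer} and \eqref{change}, the law of $\mathbf w$ weighted by $\Omega$
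becomes a product measure in the coordinates $(\yv,\hat w)$. Under its second
factor the $\hat w_x$ are independent Gamma variables with the original
parameters. Finally, $W(x+n)=\alpha_1\cdots\alpha_kW(x)$, so
$\log\beta(\hat w)=S(\bv)$.
\end{proof}

\subsection{Proofs of Propositions \ref{prop:commute} and \ref{prop:indep}}

Place site $x$ at the point $xL/n$, and let $n\to\infty$. The variable
$\log w^j_x$ has mean $O(n^{-2})$ and variance $L/n+O(n^{-2})$. Moreover,
$\E(w^j_x)^p=1+O(1/n)$ for each real $p$. So the partial sums of the
$\log w^j_x$ converge to independent Brownian motions $\log\phi_j$. By Doob's
inequality, the maximum $\Xi_n$ of their absolute values over one period has
every exponential moment bounded as $n\to\infty$.

Take $z_i(x)=Z_i(xL/n)$, and couple the walks so that they converge uniformly.
By \eqref{inverse}, $(L/n)\sh(a_i-b_j)D_{w^j}^{-1}$ acts on $E_{\alpha_i}$ as a
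Riemann sum for $G_{\phi_j}$.

Lemma \ref{lem:swap} now shows that $(b_0,b_1,G_{\phi_1}G_{\phi_0}\Zv)$ has the
same law as $(b_1,b_0,G_{\phi_1}G_{\phi_0}\Zv)$. Conditionally on $b_j$, the
function $\phi_j$ is a random weight with parameter $b_j$. This proves
Proposition \ref{prop:commute} for almost all $(b,b')$. It holds for all
$(b,b')$ because the laws are weakly continuous in the parameters.

Next, $Y_i^{(n)}:=(L/n)^{k+1}|y_i|$ converges uniformly to $Y_i$. Let $F$ and $g$
be bounded and continuous, with $F$ supported on $\{\max_iY_i(0)\le K\}$. By
\eqref{inverse},
\[
 Y_i^{(n)}(0)\ge c\,e^{-C\Xi_n}\prod_j|\sh(a_i-b_j)|^{-1}.
\]
Hence $\Omega F\le C_Ke^{C\Xi_n}$, which is uniformly integrable. So Lemma
\ref{lem:indep} passes to the limit and gives \eqref{indep} for such $F$ and
$g$. The general case follows by monotone class and monotone convergence
arguments. \qed

\section{The common eigenfunction}\label{sec:eig}

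In this section the slopes need not be distinct. We write
$\Zv(t):=(Z_{\theta_i}(t,\cdot))_{i=1}^k$, $\ev:=\Zv(0)$, and
$\|\log\Zv\|:=\max_i\sup_{[0,L]}|\log Z_i|$.

\subsection{Finiteness of moments}\label{sub:facts}

The periodic function $\tilde Z_\theta:=e^{-\theta x}Z_\theta$ is propagated on
the circle by the kernel
\[
 \ZZ^\theta_{t',t}(x,y):=\sum_{m\in\Z}\ZZ_{t',t}(x,y+mL)\,e^{\theta(y+mL-x)} .
\]
We use the following standard facts; see \cite{BC,GK1,GK2,GK3}.
\begin{enumerate}[(a)]
\item The Green function is positive and continuous. Green functions over
disjoint time intervals are independent. The law is invariant under space-time
shifts and under exchanging $x$ and $y$. The solution $Z_\theta(t,x)$ is the
$L^2$ limit of the solutions with spatially mollified noise, locally uniformly
in complex $\theta$.
\item (Shear.) For fixed real $\theta$, the field $\ZZ^\theta_{0,t}(x,y)$ has the
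law of $e^{\theta^2t/2}\ZZ^0_{0,t}(x+\theta t,y)$.
\item The variable $\sup_{x,y}|\log\ZZ^0_{0,1}(x,y)|$ has all exponential
moments. By (b), the same holds for every real $\theta$.
\end{enumerate}

\begin{lemma}\label{lem:mom}
For every $t_0$, the variable $\sup_{t\le t_0}\|\log\Zv(t)\|$ has all
exponential moments.
\end{lemma}

\begin{proof}
We use an argument going back to Mueller \cite{Mu}. Let $T_1>0$ be the first
time at which $\sup_x|\log\tilde Z_\theta|=1$. Restart from the constant $1$ at
this time, and repeat, to obtain independent copies $T_2,T_3,\dots$. By
linearity and positivity, $|\log\tilde Z_\theta|\le m$ up to time
$T_1+\dots+T_m$. The probability that this sum is at most $t_0$ is bounded by
$e^{ut_0}(\E e^{-uT_1})^m$, and $\E e^{-uT_1}\to0$ as $u\to\infty$.
\end{proof}

\subsection{Construction of the eigenfunction}

Let $\mathcal F_\s$ be the space of measurable functions on $\prod_i\CC_{a_i}$
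which are homogeneous of degree $s_i$ in $Z_i$ and satisfy
$|F(\Zv)|\le Ce^{C\|\log\Zv\|}$ for some $C$. Since
\begin{equation}\label{Gbound}
 \|\log G_\phi\Zv\|\le\|\log\Zv\|+2\|B\|_\infty+C(1+|b|),
\end{equation}
each $\A_b$ preserves $\mathcal F_\s$.

For $Z\in\CC_a$ and $V\in\CC_{-a}$, put $\langle Z,V\rangle:=\int_0^LZV$. The
adjoint $G_\phi^*$ of $G_\phi$ with respect to this pairing is an integral over
$[y,y+L]$ with a positive kernel, and it preserves $\CC_{-a}$.

Let $\omega=(\phi_1,\dots,\phi_k)$ consist of independent random weights with
parameters $a_1,\dots,a_k$. As $G_{\phi_i}$ has rank one on $\CC_{a_i}$, we have
\begin{equation}\label{rankone}
 G_{\phi_k}\cdots G_{\phi_1}Z_i=\langle Z_i,V_i(\omega)\rangle\,U_i(\omega),
\end{equation}
where $U_i:=G_{\phi_k}\cdots G_{\phi_{i+1}}\phi_i$ and
$V_i:=G_{\phi_1}^*\cdots G_{\phi_{i-1}}^*(1/\phi_i)$. The suprema of
$|\log U_i|$ and $|\log V_i|$ over $[0,L]$ have Gaussian tails. Put
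\[
 \sigma:=\sum_is_i,\qquad \gamma:=\sum_is_i\theta_i .
\]

\begin{proposition}\label{prop:eig}
For real $\s$ and $\thv$ there is a positive $\psi\in L^2(\omega)$ such that
\begin{equation}\label{f}
 f(\Zv):=\E\Big[\psi(\omega)\prod_i\langle Z_i,V_i(\omega)\rangle^{s_i}\Big]
\end{equation}
satisfies $\A_bf=r(b)f$ for all $b\in\R$, with $r(b)>0$. Moreover,
$f(\Zv(\cdot+c))=e^{\gamma c}f(\Zv)$ for all $c\in\R$.

Near any real point, $\psi$ can be chosen holomorphic in $(\s,\thv)$. The
eigenvalue $r(b;\s)$ is holomorphic for $|\im b|<1$ and $\s$ near any real
point, and there $|r|\le e^{C(1+|b|)}$. At $\s=0$ we have $r=1$.
\end{proposition}

\begin{proof}
The kernel
$K(\omega,\omega'):=\prod_i\langle U_i(\omega),V_i(\omega')\rangle^{s_i}$ is
positive and square integrable. By Jentzsch's theorem \cite[Theorem V.6.6]{Sch},
its spectral radius $\kappa$ is a positive, algebraically simple eigenvalue with
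a positive eigenfunction $\psi$. Define $f\in\mathcal F_\s$ by \eqref{f}, and put
$\mathsf C:=\A_{a_1}\cdots\A_{a_k}$. By \eqref{rankone},
\[
 \mathsf CF(\Zv)=\E\Big[F(\Uv(\omega))\prod_i\langle Z_i,V_i(\omega)\rangle^{s_i}\Big],
 \qquad F\in\mathcal F_\s .
\]
Since $f(\Uv)=\kappa\psi$, we get $\mathsf Cf=\kappa f$. Conversely, let
$F\in\mathcal F_\s$ satisfy $\mathsf CF=\kappa F$. Then $F(\Uv)$ is a multiple of
$\psi$, and so $F$ is a multiple of $f$.

Hence $f$ is an eigenfunction of every operator on $\mathcal F_\s$ which
commutes with $\mathsf C$. This applies to $\A_b$, by Proposition
\ref{prop:commute}. It also applies to translations, since the periodic bridge
has stationary increments. The eigenvalue of the translation by $c$ is a
continuous positive character of $\R$. It equals $e^{\gamma L}$ at $c=L$, so it
is $e^{\gamma c}$.

Each $\langle U_i(\omega),V_i(\omega')\rangle$ is the integral of a positive
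random function times the exponential of a linear form in $\thv$ with bounded
coefficients. For small $\im\thv$ it therefore stays in the sector $|\arg|<1$,
and its modulus is comparable to its value at $\re\thv$. So $K$ is holomorphic in
$(\s,\thv)$ as a Hilbert--Schmidt operator, and perturbation theory of a simple
eigenvalue \cite{Ka} applies to $\psi$. In the same way, $\im b$ contributes a
phase of at most $|\im b|/2$ to the integrand of \eqref{G}. The claims about
$r(b)=\A_bf(\ev)/f(\ev)$ follow from this and from \eqref{Gbound}.
\end{proof}

\subsection{Markov generator of the stochastic heat equation}

For smooth $\Zv$, put $p_i:=Z_iV_i/\langle Z_i,V_i\rangle$ and
$s_{il}:=s_is_l-s_i\mathbf 1_{i=l}$. The generator of \eqref{SHE}, applied to
$f$, is
\[
 \gen f(\Zv):=\E\bigg[\psi\prod_i\langle Z_i,V_i\rangle^{s_i}
 \bigg(\sum_i\frac{s_i\langle Z_i'',V_i\rangle}{2\langle Z_i,V_i\rangle}
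 +\frac12\sum_{i,l}s_{il}\int_0^Lp_ip_l\bigg)\bigg].
\]
Define $\Lambda_*:=\gen f(\ev)/f(\ev)$. By Proposition \ref{prop:eig}, it is
real-analytic in $(\s,\thv)$.

\begin{proposition}\label{prop:gen}
We have $\gen f(\Zv)=\Lambda_*f(\Zv)$ for all smooth $\Zv$. Moreover, with
$b=-L(\mu+\frac12)$ and $c_*:=\sigma(\sigma+1)/(2L)$,
\begin{equation}\label{rexp}
 r(b)\prod_ie^{s_i(b-a_i)/2}
 =\mu^{-\sigma}e^{-\gamma/\mu}
 \Big(1+\frac{\Lambda_*-c_*}{\mu^2}+o(\mu^{-2})\Big),\qquad\mu\to+\infty .
\end{equation}
\end{proposition}

\begin{proof}
Fix a smooth $\Zv$. Write $x'=x+1/\mu$, and put
\[
 \hat Z_i(x):=\mu e^{(b-a_i)/2}G_\phi Z_i(x')
 =\int_0^L\mu e^{-\mu y}\,e^{B(x')-B(x'-y)-y/2}Z_i(x'-y)\,dy .
\]
By Proposition \ref{prop:eig},
\begin{equation}\label{hatZ}
 \E f(\hat\Zv)=\mu^\sigma e^{\gamma/\mu}\,r(b)\prod_ie^{s_i(b-a_i)/2}\cdot f(\Zv).
\end{equation}
We expand the left side. Freeze $\omega$, and let
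$\eta_i:=\langle\hat Z_i,V_i\rangle/\langle Z_i,V_i\rangle-1$. The increment
$B(x')-B(x'-y)$ has variance $y-y^2/L$. Hence
\[
 \E\hat Z_i(x)=\int_0^L\mu e^{-\mu y-y^2/2L}Z_i(x'-y)\,dy
 =Z_i(x)+\frac{\frac12Z_i''(x)-Z_i(x)/L}{\mu^2}+O(\mu^{-3}).
\]

To find the fluctuations, write the increment as
$\int(\mathbf 1_{[x'-y,x']}(z)-y/L)\,\zeta(dz)$, where $\zeta$ is a white noise on
the circle. The Malliavin derivative of $\mu\eta_i$ at $z$ is then
\[
 \frac{\mu}{\langle Z_i,V_i\rangle}\int_0^L\!\!\int_0^L\mu e^{-\mu y}
 e^{B(x')-B(x'-y)-y/2}Z_i(x'-y)V_i(x)
 \Big(\mathbf 1_{[x'-y,x']}(z)-\frac yL\Big)\,dx\,dy .
\]
Since $\int_0^\infty\mu^2ye^{-\mu y}dy=1$ and $V_i$ is continuous, this tends to
$p_i(z)-1/L$ in $L^4$, uniformly in $z$. Its $L^4$ norm is at most
$C\|p_i\|_\infty$. The Gaussian Poincar\'e inequality in $L^4$ now gives
$\mu\eta_i\to\int(p_i-1/L)\,d\zeta$ in $L^4$, and
$\|\mu\eta_i\|_4\le C\|p_i\|_\infty$. In particular,
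\[
 \mu^2\,\E\eta_i\eta_l\to\int_0^Lp_ip_l-\frac1L .
\]

As $|\log(1+\eta_i)|\le2\|B\|_\infty+C$, Taylor's formula gives
\[
 \prod_i(1+\eta_i)^{s_i}=1+\sum_is_i\eta_i+\frac12\sum_{i,l}s_{il}\eta_i\eta_l
 +O\big(|\eta|^3e^{C\|B\|_\infty}\big).
\]
The remainder has expectation $O(\mu^{-3})$ by H\"older's inequality. All bounds
are polynomial in the $\|p_i\|_\infty$, so we may integrate over $\omega$. We
have $\sigma/L+\sum_{i,l}s_{il}/(2L)=c_*$, and therefore
\[
 \E f(\hat\Zv)=f(\Zv)+\mu^{-2}\big(\gen f(\Zv)-c_*f(\Zv)\big)+o(\mu^{-2}).
\]
By \eqref{hatZ}, the ratio $\E f(\hat\Zv)/f(\Zv)$ does not depend on $\Zv$. Both
claims follow.
\end{proof}

\subsection{Proof of Theorem \ref{thm:growth}}

We first show that
\begin{equation}\label{evolution}
 \E f(\Zv(t))=e^{t\Lambda_*}f(\ev).
\end{equation}
Let the superscript $\delta$ denote convolution in $x$ with a smooth, even,
compactly supported approximate identity. Write $Z_i=Z_{\theta_i}(t,\cdot)$. The
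process $\langle Z_i^\delta,V_i\rangle=\langle Z_i,V_i^\delta\rangle$ is a
semimartingale with drift $\frac12\langle(Z_i^\delta)'',V_i\rangle$. The
covariation rate of two such processes is $\int_0^LZ_iV_i^\delta Z_lV_l^\delta$.

Apply It\^o's formula to $\prod_i\langle Z_i^\delta,V_i\rangle^{s_i}$, and
integrate against $\psi$. The resulting drift differs from
$\gen f(\Zv^\delta)=\Lambda_*f(\Zv^\delta)$ only in that
$\int Z_iV_i^\delta Z_lV_l^\delta$ replaces $\int Z_i^\delta V_iZ_l^\delta V_l$.
These two integrals have the same limit as $\delta\to0$. By Lemma \ref{lem:mom}
and the Gaussian tails of $\log V_i$, the martingale parts have mean zero and
dominated convergence applies. We obtain
$\E f(\Zv(t))=f(\ev)+\Lambda_*\int_0^t\E f(\Zv(t'))\,dt'$, which is
\eqref{evolution}.

Now let $t\ge1$. Put $N_i:=\int_0^L\tilde Z_{\theta_i}(t-1,y)\,dy$ and
$\Xi:=\max_i\sup_{x,y}|\log\ZZ^{\theta_i}_{t-1,t}(x,y)|$. Then $\Xi$ is
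independent of the $N_i$, and
$e^{-\Xi}N_i\le\tilde Z_{\theta_i}(t,\cdot)\le e^{\Xi}N_i$. By \eqref{f}, both
$f(\Zv(t))/f(\ev)$ and $\prod_iZ_{\theta_i}(t,0)^{s_i}$ lie between
$e^{-|\s|\Xi}\prod_iN_i^{s_i}$ and $e^{|\s|\Xi}\prod_iN_i^{s_i}$, where
$|\s|=\sum_i|s_i|$. So \eqref{evolution} gives
\begin{equation}\label{uniform}
 \Big|\log\E\prod_iZ_{\theta_i}(t,0)^{s_i}-t\Lambda_*\Big|
 \le\log\E e^{|\s|\Xi}-\log\E e^{-|\s|\Xi}.
\end{equation}
By fact (c), the right side is finite and independent of $t$, and it tends to
zero with $\s$.

Hence $\Lambda=\Lambda_*$. The large deviation principle follows from the
G\"artner--Ellis theorem. Taking $\s=\mathbf u/\sqrt t$ in \eqref{uniform} shows
that the moment generating functions of the centered and scaled heights converge
for all real $\mathbf u$. This gives the last claim. \qed

\section{Solving for the eigenvalue}\label{sec:solve}

Here we prove Theorem \ref{thm:main}, with $r$ the eigenvalue from Proposition
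\ref{prop:eig}. We assume that $a_1<\dots<a_k$.

\subsection{The closed equation}

For $\bv$ as in \eqref{interlace}, put
\begin{equation}\label{tau}
 x=S(\bv),\qquad
 \tau_i=\frac{\prod_j|\sh(b_j-a_i)|}{\prod_{l\ne i}|\sh(a_l-a_i)|}.
\end{equation}
Comparing residues, and the behavior as $y\to\pm\infty$, gives
\begin{equation}\label{partial}
 \frac{\prod_j\sh(y-b_j)}{\prod_i\sh(y-a_i)}
 =\sh(y-x)-\sum_i\frac{\tau_i}{\sh(y-a_i)} .
\end{equation}
For any $x$ and any positive $\tau_i$, the right side changes sign on each of the
$k+1$ intervals cut out by the $a_i$. So \eqref{tau} is a bijection from the
region \eqref{interlace} onto $\R\times(0,\infty)^k$, and its inverse is given
by \eqref{roots}. This is the change of variables in the Dixon--Anderson
integral \cite{An}. We have
\[
 \frac{\partial\log\tau_i}{\partial b_j}=\frac12+\frac{e^{a_i}}{e^{b_j}-e^{a_i}},
 \qquad\frac{\partial x}{\partial b_j}=1,
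\]
so the Cauchy determinant gives
\begin{equation}\label{DA}
 \Omega(\bv)\,d\bv=\mathrm{const}\cdot dx\prod_i\frac{d\tau_i}{\tau_i}.
\end{equation}

Suppose first that all $s_i<0$, and apply Proposition \ref{prop:indep} with
$F=f$. By Proposition \ref{prop:eig},
\[
 \E[f(\Yv)\mid\bv]=f(\Zv)\prod_jr(b_j)\prod_{i,j}|\sh(b_j-a_i)|^{-s_i}.
\]
Both sides of \eqref{indep} are finite for bounded $g$, because $s_i<0$. So
\eqref{indep} says that the image under $S$ of the measure
\[
 \Omega(\bv)\prod_j\rho(b_j)\prod_{i,j}|\sh(b_j-a_i)|^{-s_i}\,d\bv
\]
is a multiple of $e^{-x^2/2L}dx$. By \eqref{tau} and \eqref{DA}, this is
\eqref{main_eq} for almost every $x$. By continuity it holds for every $x$.

To reach the other values of $\s$ we need the following lemma.

\begin{lemma}\label{lem:smooth}
For fixed $x$, the function $F(\tau):=\prod_j\rho(b_j(x,\tau))$ is smooth on
$[0,\infty)^k$ and decays rapidly with all its derivatives. With values in the
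space of such functions, it is holomorphic in $\s$ near every real point.
\end{lemma}

\begin{proof}
By \eqref{partial}, the $e^{b_j}$ are the roots of a monic polynomial whose
coefficients are affine in $\tau$ and whose constant term is fixed. Put
$N=2+|\tau|$. For $\tau\in[0,\infty)^k$ the roots are positive, so they lie in
$[cN^{-k},CN]$. Also $\max_j|b_j|\ge c\log N-C$, by \eqref{tau}.

The roots of a polynomial are H\"older continuous in its coefficients. So a
complex change of $\tau$ of size $N^{-C'}$, with $C'$ large, moves each $b_j$ by
less than $1/2$. Being symmetric in the roots, $F$ is holomorphic in this
neighborhood of $\tau$, jointly with $\s$. There $|F|\le Ce^{-c\log^2N}$, by
Proposition \ref{prop:eig}. Cauchy's estimates finish the proof.
\end{proof}

Thus the left side of \eqref{main_eq}, multiplied by $e^{x^2/2L}$, is
real-analytic in $\s\in\R^k$. It does not depend on $x$ when all $s_i<0$, so it
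does not depend on $x$ for any $\s$. This proves part (i).

\subsection{The growth rate}

By analyticity, it suffices to prove \eqref{main_Lambda} when all $s_i<0$. We do
this by letting $x\to-\infty$ in \eqref{main_eq}. Put
\[
 m(b):=\rho(b)\prod_i|\sh(b-a_i)|^{-1-s_i}.
\]
Use the coordinates $\epsilon_i:=b_i-a_i>0$, $1\le i\le k$. Then
$b_0=x-|\epsilon|$, where $|\epsilon|=\sum_i\epsilon_i$. For $x<a_1$, equation
\eqref{main_eq} reads
\begin{equation}\label{bform}
 \int m(b_0)\prod_{i=1}^k\sh(b_i-b_0)\cdot e^{H(\epsilon)}
 \prod_{i=1}^k\epsilon_i^{-1-s_i}\,d\epsilon=\mathrm{const}\cdot e^{-x^2/2L}.
\end{equation}
Here the domain is $0<\epsilon_i<a_{i+1}-a_i$, with $a_{k+1}=\infty$, and
\[
 e^{H(\epsilon)}:=\prod_{1\le i<l\le k}\sh(b_l-b_i)
 \prod_{l=1}^k\epsilon_l^{1+s_l}m(b_l).
\]
The function $H$ is smooth near $0$, and $e^H\prod_i\epsilon_i^{-1-s_i}$ is
integrable over the domain.

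Put $\mu=-x/L-\frac12$ and $\mu_0=\mu+|\epsilon|/L$, so that
$b_0=-L(\mu_0+\frac12)$. By \eqref{rexp}, uniformly in $\epsilon$,
\[
 m(b_0)\prod_i\sh(b_i-b_0)
 =e^{-x^2/2L}\,e^{-\mu|\epsilon|-|\epsilon|^2/2L}\,\mu_0^{-\sigma}e^{-\gamma/\mu_0}
 \Big(1+\frac{\Lambda-c_*}{\mu_0^2}+o(\mu^{-2})\Big).
\]
The region $|\epsilon|>\mu^{-1/2}$ contributes less than any power of $1/\mu$,
relative to $e^{-x^2/2L}$. The remaining integral is an expectation over
independent Gamma variables $\epsilon_i$ with shapes $-s_i$ and rate $\mu$. Their
normalizing constant cancels the factor $\mu^{-\sigma}$. We have
\[
 \E\epsilon_i=-s_i/\mu,\qquad\E\epsilon_i\epsilon_l=s_{il}/\mu^2 .
\]
The factors $(\mu_0/\mu)^{-\sigma}$ and $e^{-|\epsilon|^2/2L}$ contribute
$\sigma^2/(L\mu^2)$ and $-\sigma(\sigma-1)/(2L\mu^2)$, respectively. Their sum is
$c_*/\mu^2$, which cancels the term $-c_*/\mu^2$.

Write $H_i$ and $H_{il}$ for the derivatives of $H$ at $0$. Taking logarithms in
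\eqref{bform}, we find that
\[
 -\frac1\mu\Big(\gamma+\sum_is_iH_i\Big)
 +\frac1{\mu^2}\Big(\Lambda+\frac12\sum_{i,l}s_{il}H_{il}
 -\frac12\sum_is_iH_i^2\Big)+o(\mu^{-2})
\]
does not depend on $\mu$. So both brackets vanish. Now
$(\log|\sh y|)''=-1/\sh^2y$ and
$\log(\sh\epsilon/\epsilon)=\epsilon^2/24+O(\epsilon^4)$. These give
\[
 H_l=g_l'(a_l),\qquad H_{ll}=g_l''(a_l)-\frac{1+s_l}{12},\qquad
 H_{il}=\frac1{\sh^2(a_l-a_i)}\quad(i\ne l).
\]
Substituting into the second bracket gives \eqref{main_Lambda}. This proves part
(ii).

\subsection{The recursion}

Put
\[
 \Theta(x,\tau):=\frac{\prod_j\rho(b_j(x,\tau))}{\rho(x)\prod_i\rho(a_i)},
\]
so that $\Theta(x,0)=1$. Expand
$I^\s=\sum_{\mathbf n}\s^{\mathbf n}I_{\mathbf n}$, using
\begin{equation}\label{Is}
 I^\s F=(-1)^k\int_{(0,\infty)^k}\partial_1\cdots\partial_kF(\tau)
 \prod_i\frac{\tau_i^{-s_i}\,d\tau_i}{\Gamma(1-s_i)},\qquad s_i<1 .
\end{equation}
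Then \eqref{main_eq} becomes
\begin{equation}\label{recursion}
 \log r(x;\s)=c(\s)-\log\Big(1+\sum_{\mathbf n\ne0}\s^{\mathbf n}
 I_{\mathbf n}\Theta(x,\cdot)\Big),
\end{equation}
where $c(\s)$ does not depend on $x$. By Lemma \ref{lem:smooth}, we may compare
Taylor coefficients in $\s$. The terms of degree $N$ on the right involve only
the terms of $\log r$ of degree less than $N$. Additive constants in $\log r$
cancel in $\Theta$ and do not affect \eqref{main_Lambda}. This proves part (iii)
and completes the proof of Theorem \ref{thm:main}. \qed

\subsection{Proof of Corollary \ref{cor:cov}}

By Theorem \ref{thm:growth}, the limit is
$\partial_{s_1}\partial_{s_2}\Lambda(0;\theta,\theta')$, and it is analytic in
the slopes. So we may take $k=2$ and $y:=a_2-a_1>0$.

To first order in $s_i$, only $\tau_i$ is nonzero in \eqref{recursion}. The two
roots of \eqref{roots} which move with $\tau_i$ are then $\frac{x+a_i}2\pm v$.
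Here $v\ge|d|$, with $d=\frac{x-a_i}2$, and $\tau_i=2\cosh v-2\cosh d$. At $\s=0$
we have $\Theta=e^{-(v^2-d^2)/L}$. So \eqref{Is} and \eqref{recursion} give
\[
 \log r(x)=\mathrm{const}+\sum_is_i\Upsilon(x-a_i)+O(|\s|^2),
\]
where $\Upsilon$ is the even function
\[
 \Upsilon(y):=\int_0^\infty e^{-u}\log\Big(2\cosh\sqrt{y^2/4+Lu}
 -2\cosh\frac y2\Big)du .
\]
Put $\chi(p):=\frac p2\coth\frac p2$. We extract the coefficient of $s_1s_2$ in
\eqref{main_Lambda}. The terms with $1/\sh^2y$ cancel, and what remains is
\begin{equation}\label{Rpre}
 R=\Upsilon''(y)-\frac yL\Upsilon'(y)+\frac{\chi(y)}L .
\end{equation}

Define $p>0$ by $p(p+y)=Lu$. The argument of the logarithm in $\Upsilon$ is then
$\sh p\,\sh(p+y)$. Differentiating at fixed $u$, and then changing variables from
$u$ to $p$, we get
\[
 \Upsilon'(y)=\frac1L\int_0^\infty\big(\chi(p+y)-\chi(p)\big)e^{-p(p+y)/L}\,dp .
\]
Differentiating again, and integrating the term with $\chi'$ by parts, gives
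\[
 \Upsilon''(y)=-\frac{\chi(y)}L+\frac1{L^2}\int_0^\infty
 \big((p+y)\chi(p+y)+p\chi(p)\big)e^{-p(p+y)/L}\,dp .
\]
Hence \eqref{Rpre} becomes
\begin{equation}\label{Rchi}
 R=\frac1{L^2}\int_0^\infty\big(p\chi(p+y)+(p+y)\chi(p)\big)e^{-p(p+y)/L}\,dp ,
\end{equation}
which is \eqref{R}. \qed

\section{The winding number}\label{sec:wind}

Part (iii) of Theorem \ref{thm:winding} follows from \eqref{quenched}, Theorem
\ref{thm:growth} and the G\"artner--Ellis theorem. For the other parts we must
interchange the limit $t\to\infty$ with derivatives in $\theta$. We do this by
controlling complex slopes.

\subsection{Complex slopes}

\begin{lemma}\label{lem:sector}
Fix $t$. Almost surely, for all complex $\theta$ with $|\im\theta|<\pi/(2L)$, we
have $Z_\theta(t,0)\ne0$, and all values of
$\tilde Z_\theta(t,\cdot)/Z_\theta(t,0)$ lie in the closed sector
$|\arg|\le L|\im\theta|$.
\end{lemma}

\begin{proof}
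By conjugation and positivity we may assume that $\im\theta>0$. First let the
noise be mollified in space, and let $\mathsf w(t,x)$ be its integral in time.
Then $Z_\theta=e^{\mathsf w-ct}Y$, where $\partial_tY=\mathcal HY$ and
$\mathcal H$ is a second order elliptic operator with real, continuous,
$L$-periodic coefficients. The function
\[
 J(t,x,x'):=\im\big(\overline{Y(t,x)}\,Y(t,x')\big)
\]
solves $\partial_tJ=(\mathcal H_x+\mathcal H_{x'})J$ in the strip $0<x'-x<L$. It
is positive there at $t=0$. It vanishes for $x'=x$, and equals
$|Y|^2e^{L\re\theta}\sin(L\im\theta)\ge0$ for $x'=x+L$. Also,
$e^{-(x+x')\re\theta}J$ is periodic along the strip. By the strong maximum
principle, $J>0$ in the strip.

In particular, $Z_\theta(t,0)\ne0$. Taking the pairs $(0,x)$ and $(x,L)$, we see
that the argument of $Z_\theta(t,x)/Z_\theta(t,0)$ lies in $[0,L\im\theta]$ for
$x\in[0,L]$. Multiplying by $e^{-\theta x}$ gives the claim for mollified noise.

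Now remove the mollification. By fact (a) and Cauchy's formula, along a
subsequence the convergence is almost sure and locally uniform in $\theta$, for
all rational $x$. The sector is closed, and $Z_\theta(t,0)\ne0$ by Hurwitz's
theorem.
\end{proof}

Put $\theta_0:=\pi/(8L)$ and
$\bar Z_\theta(t):=\int_0^L\tilde Z_\theta(t,x)\,dx$. By Lemma \ref{lem:sector},
on the disc $|\theta|<\theta_0$ we have $\bar Z_\theta(t)\neq0$ and
\begin{equation}\label{quarter}
 \big|\arg\big(\tilde Z_\theta(t,x)/\bar Z_\theta(t)\big)\big|<\pi/4 .
\end{equation}
Define holomorphic functions on this disc, vanishing at $0$, by
\[
 \Delta_t(\theta):=\log\frac{Z_\theta(t,0)}{Z_0(t,0)},\qquad
 \bar\Delta_t(\theta):=\log\frac{\bar Z_\theta(t)}{\bar Z_0(t)} .
\]

\begin{lemma}\label{lem:var}
For $t\ge1$ and $|\theta|\le\theta_0/2$, we have
$\E|\Delta_t(\theta)-\theta^2t/2|^2\le Ct$.
\end{lemma}

\begin{proof}
Suppose that $g$ is holomorphic on the disc, with $\re g>0$ and $g(0)>0$. By the
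Schwarz lemma,
\begin{equation}\label{schwarz}
 |\log g(\theta)-\log g(0)|\le\log3\qquad\text{for }|\theta|\le\theta_0/2 .
\end{equation}
With \eqref{quarter}, this gives $|\Delta_t-\bar\Delta_t|\le\log3$ there.

Next,
\[
 \bar Z_\theta(2t)=\int_0^L\tilde V_\theta(z)\tilde Z_\theta(t,z)\,dz,
 \qquad \tilde V_\theta(z):=\int_0^L\ZZ^\theta_{t,2t}(x,z)\,dx .
\]
By fact (a), $\tilde V_\theta$ is independent of the noise before time $t$.
Jointly in $\theta$, it has the law of $\tilde Z_{-\theta}(t,\cdot)$. Its
integral $\bar Z_\theta'(t)$ is an independent copy of $\bar Z_\theta(t)$.
Applying \eqref{quarter} to both factors shows that
$\bar Z_\theta(2t)/(\bar Z_\theta(t)\bar Z'_\theta(t))$ has positive real part. By
\eqref{schwarz},
\[
 |\bar\Delta_{2t}-\bar\Delta_t-\bar\Delta_t'|\le\log3,
\]
where $\bar\Delta_t'$ is an independent copy of $\bar\Delta_t$. So the standard
deviation $\mathrm{sd}(t)$ of $\bar\Delta_t(\theta)$ satisfies
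\begin{equation}\label{dyadic}
 \mathrm{sd}(2t)\le\sqrt2\,\mathrm{sd}(t)+\log3 .
\end{equation}

By convexity on the real axis, we have
$\re\bar\Delta_t(\theta)\le\bar\Delta_t(\re\theta)\le\max_\pm\bar\Delta_t(\pm\theta_0)$
on the disc. The Borel--Carath\'eodory inequality then bounds $|\bar\Delta_t|$ by
$2\max_\pm\bar\Delta_t(\pm\theta_0)$ for $|\theta|\le\theta_0/2$. By Lemma
\ref{lem:mom}, $\mathrm{sd}(t)$ is therefore bounded for $t\in[1,2]$. Iterating
\eqref{dyadic} gives $\mathrm{sd}(t)\le C\sqrt t$.

Finally, $\E\Delta_t(\theta)=\theta^2t/2$. This holds for real $\theta$ by fact
(b), and for complex $\theta$ by analyticity.
\end{proof}

\subsection{Proof of Theorem \ref{thm:winding}}

By Lemma \ref{lem:var} and Cauchy's estimates, the random holomorphic functions
\[
 \mathcal Y_t(\theta):=t^{-1/2}\big(\Delta_t(\theta)-\theta^2t/2\big)
\]
are tight on $|\theta|<\theta_0/2$. By Theorem \ref{thm:growth} and Corollary
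\ref{cor:cov}, their finite-dimensional laws on the real axis converge to those
of $\mathcal A(\theta)-\mathcal A(0)$. Here $\mathcal A$ is the centered
stationary Gaussian process with covariance $R$.

A holomorphic function is determined by its values on a real interval. So
$\mathcal Y_t$ converges in law, together with all its derivatives at $0$. These
derivatives are $t^{-1/2}(\mathsf c_n(t)-t\mathbf 1_{n=2})$. The functions
$\E\,\mathcal Y_t(\theta)\mathcal Y_t(\theta')$ are holomorphic and uniformly
bounded, and they converge for real arguments. By Vitali's theorem their
derivatives converge too. This proves part (ii).

We have $\mathbf E^\xi X_t^2=\mathsf c_2(t)+\mathsf c_1(t)^2$, with
$\E\mathsf c_1(t)=0$ and $\E\mathsf c_2(t)=t$. Hence $\Sigma^2=1-R''(0)$.
Differentiating \eqref{Rchi} twice at $y=0$, and recalling that $y=L|\theta|$, we
obtain
\begin{align*}
 R''(0)&=\int_0^\infty\Big(p\chi''-\frac{2p}L(p\chi)'+\frac{2p^3}{L^2}\chi\Big)
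 e^{-p^2/L}\,dp\\
 &=1-\int_0^\infty\Big(\frac{4p}L-\frac{2p^3}{L^2}\Big)\chi(p)\,e^{-p^2/L}\,dp .
\end{align*}
The second line follows by integration by parts, using $\chi(0)=1$. This gives
\eqref{Sigma} and completes the proof. \qed

\end{document}
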